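\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Sg}{\mathfrak{S}}
\newcommand{\Ra}{\mathcal{R}}
\newcommand{\pv}{\operatorname{p.v.}}
\allowdisplaybreaks
\begin{document}

\title{An Euler-Maclaurin formula for algebraic domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an Euler-Maclaurin formula for Riemann sums over a domain bounded by a real algebraic hypersurface of degree $k$, in sufficiently many variables. With mesh $1/N$ the error is $O(N^{-k})$. This order is sharp, and it improves to $o(N^{-k})$ when the leading form is irrational. The proof gives an analogue of Birch's theorem for systems of forms with real coefficients, with a number of variables linear in the number of forms. As corollaries we obtain the Oppenheim and Davenport-Lewis conjectures for nonsingular forms of every degree in many variables, and we show that every real cubic form in $145$ variables takes arbitrarily small values at nonzero integer points.
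\end{abstract}
\maketitle

\section{Introduction}

By a classical theorem of Landau and Walfisz, when $d\ge5$ the number of integer points in a ball of radius $R$ centered at the origin differs from the volume by $O(R^{d-2})$. The exponent cannot be lowered: $|n|^2$ is an integer, so about $R^d$ points have to share about $R^2$ spheres. The power of $R$ that one saves is thus the degree of the boundary. We show that in high dimension the same saving is available in every degree, even when the equation of the boundary has arbitrary real coefficients.

A count of integer points is a Riemann sum. Brandolini, Colzani, Robins and Travaglini \cite{BCRT} studied the sums
\[
S(N)=N^{-d}\sum_{n\in\Z^d}\omega_\Omega(n/N)\,g(n/N),
\]
where $g$ is smooth and $\omega_\Omega$ is the normalized solid angle of the domain $\Omega$. They proved that for an integer polygon $S(N)$ has an asymptotic expansion in even powers of $1/N$. Their conjecture that this holds for integer polytopes in every dimension was confirmed in \cite{BCGGM}. Curved boundaries are harder. For smooth convex bodies of positive curvature, the estimates of Hlawka \cite{H} and Guo \cite{Guo} give an error $O(N^{-s})$ with $s$ slightly smaller than $2$. For arbitrary ellipsoids the optimal $O(N^{-2})$ is due to Bentkus and G\"otze \cite{BG1} for $d\ge9$ and to G\"otze \cite{G} for $d\ge5$. In higher degree, Bentkus and G\"otze \cite{BG3} obtained optimal bounds for polynomials whose leading form is essentially diagonal.

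Our main result treats general polynomials. In particular, if $F$ is any nonsingular real form of degree $k$ in $d>k(k-1)2^k$ variables and $\Omega=\{F\le1\}$, then
\[
S(N)=\int_\Omega g(x)\,dx+O(N^{-k}).
\]
When $F$ has integer coefficients we compute the coefficient of $N^{-k}$, and when $F$ is not proportional to such a form we show that this coefficient is zero. See Theorem \ref{T1}.

At this precision a Riemann sum detects whether $F(\Z^d)$ meets a given short interval, so the result is also a theorem on Diophantine inequalities. For integer forms, the distribution of the values is described by Birch's theorem \cite{B}. For irrational quadratic forms it is the subject of the Oppenheim conjecture, proved by Margulis \cite{Ma}, and of the Davenport-Lewis conjecture, proved in \cite{BG2,G}. Systems of real quadratic forms were treated by M\"uller \cite{Mu}. In higher degree there are results for diagonal forms \cite{DH,F2} and for shifts of rational forms \cite{C2}, and Schmidt \cite{S} proved that forms of odd degree in very many variables take small values. Theorem \ref{T2} gives an asymptotic formula for all systems of real forms of a common degree whose singular loci are small.

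The closest earlier work is that of Rydin Myerson \cite{RM1,RM2,RM3}. Building on \cite{BG1,Mu}, he showed that two large values of an exponential sum occur at frequencies that are either very close or well separated, provided that a certain multilinear inequality has few solutions. He verified this condition in degrees $2$ and $3$, and for generic systems in higher degree, and he applied it to forms with integer coefficients. In \cite{RM1} he also announced an application to real coefficients, of which we know no published version. We use his repulsion principle. The new step is Lemma \ref{L4}, which bounds the solutions of the multilinear inequality in every degree, with no genericity assumption, by restricting a log canonical threshold to the diagonal. This also gives a new result for integer systems, Corollary \ref{C3}. Our numbers of variables are surely not optimal, and the method says nothing in low dimension.

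\section{Euler-Maclaurin summation with a flat boundary}

We recall the simplest flat case, for comparison and to fix some notation. Write $e(t)=e^{2\pi it}$ and $\widehat f(\xi)=\int f(x)e(-\xi\cdot x)\,dx$. Let $H(s)$ be $1$ for $s<0$, $1/2$ for $s=0$, and $0$ for $s>0$. The normalized angle of the half-space $\Omega=\{x_d\le s\}$ is $H(x_d-s)$. If $g\in C_c^\infty(\R^d)$, the one-dimensional Euler-Maclaurin formula in $x_d$ and the Poisson summation formula in the other variables give
\[
S(N)=\int_\Omega g(x)\,dx-\frac{B_1(Ns)}{N}\int_{\partial\Omega}g\,d\sigma+O(N^{-2}).
\]
Here $B_1(t)=t-[t]-1/2$ for $t\notin\Z$, and $B_1(t)=0$ for $t\in\Z$. The first correction is an arithmetic factor times an integral over the boundary, and it vanishes when $s$ and $N$ are integers. In degree $k$ the first correction has the same shape, but it has order $N^{-k}$.

We shall use two classical representations of the step function:
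\begin{align}
H(s)&=\frac12-\pv\int_\R\frac{e(\alpha s)}{2\pi i\alpha}\,d\alpha&&(s\in\R),\label{step1}\\
H(s)&=\frac12+\pv\int_{-1/2}^{1/2}\frac i2\cot(\pi\alpha)\,e(\alpha s)\,d\alpha&&(s\in\Z).\label{step2}
\end{align}

\section{Euler-Maclaurin summation with an algebraic boundary}

Let $F=(F_1,\dots,F_r)$ be real forms of degree $k\ge2$ in $d$ variables, and set
\[
m(F)=\min_{\beta\in\R^r\setminus\{0\}}\operatorname{codim}\{z\in\C^d:\nabla(\beta\cdot F)(z)=0\}.
\]
For a single nonsingular form, $m(F)=d$. Our only hypothesis on $F$ is
\begin{equation}\label{hyp}
m(F)>(k-1)(k2^kr+r-1).
\end{equation}
For $r=1$ it reads $m(F)>k(k-1)2^k$.

Let $\Ra$ be the set of $a\in\R^r$ such that the form $a\cdot F$ has rational coefficients. We call $F$ \emph{irrational} if $\Ra=\{0\}$. For a single form this means that $F$ is not proportional to an integer form. If $a\in\Ra$ and $q$ is a common denominator of the coefficients of $a\cdot F$, set
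\[
\Sg(a)=q^{-d}\sum_{b\in(\Z/q\Z)^d}e(a\cdot F(b)).
\]

\begin{theorem}\label{T1}
Let $p$ be a real polynomial of degree $k\ge2$ whose leading form $F$ satisfies $m(F)>k(k-1)2^k$. Let $\Omega=\{p\le0\}$, let $g\in C_c^\infty(\R^d)$, and for real $N\ge1$ set
\[
S(N)=N^{-d}\sum_{n\in\Z^d}H(p(n/N))\,g(n/N).
\]

\noindent(1) One has $S(N)=\int_\Omega g(x)\,dx+O(N^{-k})$.

\noindent(2) If $F$ is irrational, then $S(N)=\int_\Omega g(x)\,dx+o(N^{-k})$.

\noindent(3) If $F$ has integer coefficients and $p=F-1$, then for integer $N\to\infty$
\[
S(N)=\int_\Omega g(x)\,dx+\frac{\delta(N)}{N^k}\int_{\partial\Omega}\frac{g}{|\nabla F|}\,d\sigma+o(N^{-k}),
\]
where $\delta(N)$ is given by the absolutely convergent series
\[
\delta(N)=\frac i2\sum_{a\in\Q\cap(0,1)}\Sg(a)\,e(-aN^k)\cot(\pi a).
\]
Parts (1) and (2) remain true if the weight $1/2$ on $\{p=0\}$ is replaced by any weights in $[0,1]$.
\end{theorem}

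When $\nabla p\ne0$ on $\{p=0\}$, the weight $H(p(x))$ is the normalized angle $\omega_\Omega(x)$. For a primitive integer linear form, all the sums $\Sg(a)$ with $0<a<1$ vanish, so the series for $\delta(N)$ is consistent with the flat case.

The second theorem is the local version of the first, for systems. We shall see that the image of the measure $g(x)\,dx$ under $F$ has a bounded continuous density $\rho$ on $\R^r$.

\begin{theorem}\label{T2}
Let $F$ be a system of $r$ real forms of degree $k\ge2$ satisfying \eqref{hyp}. Let $g\in C_c^\infty(\R^d)$ and $\Phi\in C_c^\infty(\R^r)$. Then, as $N\to\infty$ and uniformly in $t\in\R^r$,
\[
N^{kr-d}\sum_{n\in\Z^d}g(n/N)\,\Phi(F(n)-t)=\rho(N^{-k}t)\sum_{a\in\Ra}\Sg(a)\widehat\Phi(a)\,e(-a\cdot t)+o(1).
\]
The series converges absolutely. If $F$ is irrational, it reduces to $\int\Phi$.
\end{theorem}

No Diophantine condition is imposed on the coefficients, and systems which are only partly rational are included.

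\section{Proofs of Theorem \ref{T1} and Theorem \ref{T2}}

Throughout this section $p=(p_1,\dots,p_r)$ is a system of real polynomials of degree $k$ whose leading forms $F$ satisfy \eqref{hyp}. Fix $c$ and $\kappa$ with
\[
k2^kr<c<\frac{m(F)}{k-1}-(r-1),\qquad \kappa=2^{1-k}c>2kr.
\]
Set $p_N(x)=N^kp(x/N)$, a system which again has leading forms $F$, and define
\[
E_N(\alpha)=N^{-d}\sum_{n\in\Z^d}g(n/N)\,e(\alpha\cdot p_N(n)),\qquad
I(\gamma)=\int_{\R^d}g(x)\,e(\gamma\cdot p(x))\,dx.
\]
We write $\|x\|$ for the distance from $x$ to the nearest integer point. Implied constants do not depend on $N$ or on the frequencies. Both theorems follow from the next lemma, whose proof is postponed.

\begin{lemma}\label{L3}
(1) One has $I(\gamma)\ll(1+|\gamma|)^{-\kappa}$. Hence the image of $g(x)\,dx$ under $p$ has the bounded continuous density $\rho(s)=\int I(\gamma)e(-\gamma\cdot s)\,d\gamma$.

\noindent(2) Uniformly over the unit cubes $J\subset\R^r$, one has $\int_J|E_N|\ll N^{-kr}$. If $r=1$, there is $\eta>0$ such that for $0<\varepsilon\le1$
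\[
\int_{N^{1/2-k}\le|\alpha|\le\varepsilon}|E_N(\alpha)|\frac{d\alpha}{|\alpha|}\ll\varepsilon^\eta N^{-k}+N^{-\kappa/2}.
\]

\noindent(3) Uniformly over the unit cubes $J$, one has $\sum_{a\in\Ra\cap J}|\Sg(a)|\ll1$. If $r=1$, then $\sum_{a\in\Ra,\,0<|a|\le1}|\Sg(a)|/|a|<\infty$.

\noindent(4) Assume that $p=F$ or that $F$ is irrational. If $K$ is continuous and $K(\alpha)\ll(1+|\alpha|)^{-r-1}$, then as $N\to\infty$, uniformly in $t\in\R^r$,
\[
N^{kr}\int_{\R^r}K(\alpha)E_N(\alpha)e(-\alpha\cdot t)\,d\alpha=\rho(N^{-k}t)\sum_{a\in\Ra}\Sg(a)K(a)e(-a\cdot t)+o(1).
\]
\end{lemma}

\begin{proof}[Proof of Theorem \ref{T2}]
Write $\Phi(F(n)-t)=\int\widehat\Phi(\alpha)e(\alpha\cdot(F(n)-t))\,d\alpha$, sum over $n$, and apply Lemma \ref{L3} with $p=F$ and $K=\widehat\Phi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Here $r=1$. Let $K$ be an odd function, continuous away from the origin, with $K(\alpha)=-(2\pi i\alpha)^{-1}+O(|\alpha|)$ near the origin and $K(\alpha)\ll\alpha^{-2}$ at infinity. Define
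\[
H_K(s)=\frac12+\pv\int K(\alpha)e(\alpha s)\,d\alpha,\qquad
S_K(N)=N^{-d}\sum_ng(n/N)H_K(p_N(n)).
\]
Fix a smooth even function $\chi$ with $0\le\chi\le1$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$.

We first remove the low frequencies. Let $K_0(\alpha)=-\chi(N^{k-1/2}\alpha)/(2\pi i\alpha)$. Then $H_{K_0}(p_N(n))=h(N^{1/2}p(n/N))$, where $h$ is a fixed bounded function with bounded derivatives of all orders. The derivatives of order $j$ of $g(x)h(N^{1/2}p(x))$ are $O(N^{j/2})$. By the Poisson summation formula, $S_{K_0}(N)$ therefore differs by $O(N^{-\kappa})$ from
\[
\int g(x)h(N^{1/2}p(x))\,dx=\frac{I(0)}2-\pv\int\chi(N^{-1/2}\gamma)\frac{I(\gamma)}{2\pi i\gamma}\,d\gamma.
\]
By \eqref{step1}, the same expression without the cutoff $\chi$ equals $\int_\Omega g$. By Lemma \ref{L3}(1) the cutoff costs $O(N^{-\kappa/2})$, and $\kappa/2>k$. Hence
\[
S_K(N)=\int_\Omega g+\int(K-K_0)(\alpha)E_N(\alpha)\,d\alpha+o(N^{-k}).
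\]

Fix $0<\varepsilon\le1/2$ and set $K_\varepsilon(\alpha)=(1-\chi(\alpha/\varepsilon))K(\alpha)$. For large $N$ the function $K-K_0-K_\varepsilon$ is supported in $|\alpha|\le2\varepsilon$. It is $O(|\alpha|)$ for $|\alpha|\le N^{1/2-k}$, and $O(1/|\alpha|)$ elsewhere. By Lemma \ref{L3}(2),
\begin{equation}\label{SK}
S_K(N)=\int_\Omega g+\int K_\varepsilon(\alpha)E_N(\alpha)\,d\alpha+O(\varepsilon^\eta N^{-k})+o(N^{-k}),
\end{equation}
where the constant in the $O$ term does not depend on $\varepsilon$. Taking $\varepsilon=1/2$ and using Lemma \ref{L3}(2) again, we get $S_K(N)=\int_\Omega g+O(N^{-k})$. If $F$ is irrational, then $\int K_\varepsilon E_N=o(N^{-k})$ by Lemma \ref{L3}(4), because $K_\varepsilon(0)=0$. Letting $\varepsilon\to0$, we get $S_K(N)=\int_\Omega g+o(N^{-k})$.

To prove (1) and (2), let $\varphi\ge0$ be smooth, even, supported in $[-1,1]$ and with integral $1$. For $T\ge1$ take $K(\alpha)=-\widehat\varphi(\alpha/T)/(2\pi i\alpha)$. Then $H_K$ is the convolution of $H$ with $T\varphi(T\cdot)$. Choose nonnegative smooth functions $\Phi$ and $g^*$ with compact support, such that $\Phi\ge1$ on $[-1,1]$ and $g^*\ge|g|$. For any choice of the weights on $\{p=0\}$,
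\[
|S(N)-S_K(N)|\le N^{-d}\sum_ng^*(n/N)\Phi(Tp_N(n))=\frac1T\int\widehat\Phi(\alpha/T)E_N^*(\alpha)\,d\alpha,
\]
where the asterisk refers to the weight $g^*$. For $T=1$ this is $O(N^{-k})$, which proves (1). If $F$ is irrational, it equals $N^{-k}(T^{-1}\widehat\Phi(0)\rho^*(0)+o(1))$, and (2) follows on letting $T\to\infty$.

To prove (3), take $K(\alpha)=(i/2)\cot(\pi\alpha)$ on $[-1/2,1/2]$ and $K=0$ elsewhere. The numbers $p_N(n)=F(n)-N^k$ are integers, so $S_K(N)=S(N)$ by \eqref{step2}. The exponential sum of $p$ is that of $F$ multiplied by $e(-\alpha N^k)$. Apply Lemma \ref{L3}(4) to $F$, with $t=N^k$ and $\Ra=\Q$:
\[
N^k\int K_\varepsilon(\alpha)E_N(\alpha)\,d\alpha=\Big(\int_{\partial\Omega}\frac g{|\nabla F|}\,d\sigma\Big)\sum_{a\in\Q}\Sg(a)K_\varepsilon(a)e(-aN^k)+o(1).
\]
We used the coarea formula for the density at $1$, which applies since $\nabla F\ne0$ on $\{F=1\}$ by Euler's identity. By Lemma \ref{L3}(3) and periodicity, the last series tends to $\delta(N)$ as $\varepsilon\to0$, uniformly in $N$. Now \eqref{SK} gives (3).
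\end{proof}

It remains to prove Lemma \ref{L3}, and for this we need three more lemmas. For $\beta\in\R^r$ and $X=(x_1,\dots,x_{k-1})\in(\R^d)^{k-1}$, let
\[
\Gamma_\beta(X)=\nabla\,\partial_{x_1}\cdots\partial_{x_{k-1}}(\beta\cdot F)\in\R^d,
\]
where $\partial_x$ is the derivative along the vector $x$. This map is linear in $\beta$ and in each $x_j$, and
\[
\Gamma_\beta(z,\dots,z)=(k-1)!\,\nabla(\beta\cdot F)(z).
\]

\begin{lemma}\label{L4}
Uniformly in $|\beta|=1$ and $\varepsilon>0$,
\[
\big|\{X\in[-2,2]^{d(k-1)}:|\Gamma_\beta(X)|\le\varepsilon\}\big|\ll\varepsilon^c.
\]
\end{lemma}

\begin{proof}
For a polynomial map $G$ on $\C^n$ and a point $x$, the log canonical threshold $\operatorname{lct}_x(G)$ is the supremum of the $s\ge0$ such that $|G|^{-2s}$ is integrable near $x$. We use two known facts.

(a) If $Y$ is a complex affine subspace through $x$ on which $G$ is not identically zero, then $\operatorname{lct}_x(G)\ge\operatorname{lct}_x(G|_Y)$. This is \cite[Proposition 2.2]{DK}.

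(b) If $G$ has real coefficients, $x$ is real and $s<\operatorname{lct}_x(G)$, then $|G|^{-s}$ is integrable near $x$ in $\R^n$. See \cite{Sa}. Indeed, by Hironaka's theorem there is a proper birational map, defined over $\R$, such that near each real point, in suitable real coordinates, the pullback of $|G|$ is comparable to $\prod|y_j|^{a_j}$ and the Jacobian is comparable to $\prod|y_j|^{b_j}$. The complex and the real integrability conditions at such a point are both $b_j-sa_j>-1$ for all $j$.

After permuting the forms and multiplying $\beta$ by a scalar of size comparable to $1$, we may assume that $\beta=(\beta',1)$ with $\beta'\in[-1,1]^{r-1}$. Consider the polynomial map $G(\beta',X)=\Gamma_{(\beta',1)}(X)$, and write $m=m(F)$.

Fix a real $\beta_0=(\beta_0',1)$. The zeros of $\nabla(\beta_0\cdot F)$ form a cone of codimension at least $m$. Hence some $m$-dimensional subspace $W\subset\C^d$ meets this cone only at the origin, and by homogeneity $|\nabla(\beta_0\cdot F)(z)|\asymp|z|^{k-1}$ on $W$. The restriction of $G$ to
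\[
Y=\{(\beta_0',z,\dots,z):z\in W\}
\]
therefore has threshold $m/(k-1)$ at $(\beta_0',0)$. Set $s=c+r-1<m/(k-1)$. By (a) and (b), $|G|^{-s}$ is integrable in a real neighborhood of $(\beta_0',0)$. Since $G$ is homogeneous in $X$, and by compactness in $\beta_0'$, it is integrable on $[-2,2]^{r-1}\times[-2,2]^{d(k-1)}$.

We may assume $\varepsilon\le1$. If $|G(\beta',X)|\le\varepsilon$, then $|G(\beta'',X)|\ll\varepsilon$ for all $|\beta''-\beta'|\le\varepsilon$. If $V$ is the measure in the statement, Chebyshev's inequality gives $\varepsilon^{r-1}V\ll\varepsilon^s$, as required.
\end{proof}

Part (3) of the next lemma is the repulsion principle of \cite{RM1}. The smooth weight avoids a loss of $N^\varepsilon$, which we could not afford. Set
\[
\Delta(\beta)=N^{-k}|\beta|^{-1}+|\beta|^{1/(k-1)}.
\]

\begin{lemma}\label{L5}
Let $w\in C_c^\infty(\R^d)$, let $Q$ be any real polynomial of degree less than $k$, and let
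\[
U=N^{-d}\sum_{n\in\Z^d}w(n/N)\,e(\beta\cdot F(n)+Q(n)).
\]
The constants below do not depend on $Q$, and they depend on $w$ only through bounds for its support and for finitely many derivatives.

\noindent(1) For every fixed $A>0$, and uniformly in $1\le B\le N$,
\[
|U|^{2^{k-1}}\ll B^{-d(k-1)}\sum_{X\in(\Z\cap[-B,B])^{d(k-1)}}(1+N\|\Gamma_\beta(X)\|)^{-A}.
\]

\noindent(2) One has $U\ll\Delta(\beta)^\kappa$. In particular $E_N(\beta)\ll\Delta(\beta)^\kappa$.

\noindent(3) For all $\alpha$ and $\beta$, one has $|E_N(\alpha)E_N(\alpha+\beta)|\ll\Delta(\beta)^\kappa$.
\end{lemma}

\begin{proof}
(1) If $f$ is supported in a cube of side $O(N)$, van der Corput's inequality states that
\[
\Big|N^{-d}\sum_nf(n)\Big|^2\ll B^{-d}\sum_{x\in(\Z\cap[-B,B])^d}\Big|N^{-d}\sum_nf(n+x)\overline{f(n)}\Big|.
\]
Apply it $k-1$ times, together with the Cauchy-Schwarz inequality. In the resulting inner sum the phase is $\Gamma_\beta(X)\cdot n$ plus a constant. The weight is a smooth function of $n/N$, whose support and derivatives are bounded uniformly in $X$. By the Poisson summation formula, the normalized inner sum is $O((1+N\|\Gamma_\beta(X)\|)^{-A})$.

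(2) Choose $c_0>0$ such that $|\Gamma_\beta(X)|\le1/2$ whenever $X\in[-B,B]^{d(k-1)}$ and $|\beta|B^{k-1}\le c_0$. If $|\beta|>c_0$ the claim is trivial. Otherwise take
\[
B=\min\{N,(c_0/|\beta|)^{1/(k-1)}\},\qquad T=\min\{B,N|\beta|B^{k-1}\}.
\]
Then $T\asymp\min\{N^k|\beta|,N,|\beta|^{-1/(k-1)}\}$. The middle term is a weighted geometric mean of the other two, so $T\asymp1/\Delta(\beta)$. By the choice of $B$,
\[
N\|\Gamma_\beta(X)\|=N|\Gamma_\beta(X)|\ge T\,|\Gamma_{\beta/|\beta|}(X/B)|.
\]
Since $T\le B$, the quantity $1+T|\Gamma_{\beta/|\beta|}(Y)|$ changes by a bounded factor when $Y\in[-2,2]^{d(k-1)}$ moves by $O(1/B)$. Take $A>c$. By (1), Lemma \ref{L4} and a dyadic decomposition,
\[
|U|^{2^{k-1}}\ll\int_{[-2,2]^{d(k-1)}}\big(1+T|\Gamma_{\beta/|\beta|}(Y)|\big)^{-A}dY\ll T^{-c}.
\]

(3) The product $E_N(\alpha+\beta)\overline{E_N(\alpha)}$ equals
\[
N^{-d}\sum_{x\in\Z^d}N^{-d}\sum_{n\in\Z^d}g\Big(\frac{n+x}N\Big)\overline{g\Big(\frac nN\Big)}\,
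e\big((\alpha+\beta)\cdot p_N(n+x)-\alpha\cdot p_N(n)\big).
\]
Only $O(N^d)$ values of $x$ contribute. For each of them the phase is $\beta\cdot F(n)$ plus a polynomial in $n$ of degree less than $k$, and (2) applies.
\end{proof}

The next lemma locates the peaks of $E_N$.

\begin{lemma}\label{L6}
(1) Assume that $a=0$, or that $a\in\Ra$ and $p=F$. Then, as $N\to\infty$, $E_N(a+N^{-k}\gamma)\to\Sg(a)I(\gamma)$ locally uniformly in $\gamma$.

\noindent(2) Assume that $N_j\to\infty$, $\alpha_j\to a$ and $\inf_j|E_{N_j}(\alpha_j)|>0$. Then $a\in\Ra$. If moreover $a=0$ or $p=F$, the sequence $N_j^k(\alpha_j-a)$ is bounded.
\end{lemma}

\begin{proof}
(1) Let $q$ be a common denominator of the coefficients of $a\cdot F$, with $q=1$ if $a=0$. On each residue class $n\equiv b\pmod q$ the factor $e(a\cdot p_N(n))$ equals $e(a\cdot F(b))$. What remains is a Riemann sum for $q^{-d}I(\gamma)$.

(2) By Lemma \ref{L5}(1) with $B$ fixed,
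\[
\limsup_{j}|E_{N_j}(\alpha_j)|^{2^{k-1}}\ll B^{-d(k-1)}\,\#\{X\in(\Z\cap[-B,B])^{d(k-1)}:\Gamma_a(X)\in\Z^d\}.
\]
Suppose that $a\notin\Ra$. Then some component of $\Gamma_a$ is a polynomial in $X$ with an irrational coefficient. Apply to its coefficients a $\Q$-linear map $\R\to\Q$ which annihilates $1$ but not that coefficient. This gives a nonzero polynomial which vanishes at every $X$ counted above. The right hand side is therefore $O(1/B)$, and letting $B\to\infty$ we reach a contradiction.

For the last claim, write $n=qn'+b$ as in (1). The sum over each class has the form considered in Lemma \ref{L5}, with $N_j/q$ in place of $N$ and $\beta=q^k(\alpha_j-a)$. By part (2) of that lemma, $N_j^{-k}|\alpha_j-a|^{-1}+|\alpha_j-a|^{1/(k-1)}$ is bounded below. The second term tends to $0$, and the claim follows.
\end{proof}

\begin{proof}[Proof of Lemma \ref{L3}]
(1) Put $\beta=N^{-k}\gamma$ in Lemma \ref{L5}(2) and let $N\to\infty$. Since $\kappa>r$, the function $I$ is integrable, and Fourier inversion applies.

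(2) By Lemma \ref{L5}(3), the distance between two points of the set $\{|E_N|\ge\lambda\}$ is
\[
\text{either}\quad\ll N^{-k}\lambda^{-2/\kappa}\qquad\text{or}\quad\gg\lambda^{2(k-1)/\kappa}.
\]
Let $J$ be a cube of side $\ell\gg\lambda^{2(k-1)/\kappa}$. Cut it into cubes whose side is a small multiple of $\lambda^{2(k-1)/\kappa}$. Each of them meets $\{|E_N|\ge\lambda\}$ in a set of diameter $O(N^{-k}\lambda^{-2/\kappa})$, so that
\[
\big|J\cap\{|E_N|\ge\lambda\}\big|\ll\ell^rN^{-kr}\lambda^{-2kr/\kappa}.
\]
Set $\eta_0=1-2kr/\kappa>0$. Summing over dyadic $\lambda\le\theta$, we obtain
\begin{equation}\label{small}
\int_{J\cap\{|E_N|\le\theta\}}|E_N|\ll\ell^rN^{-kr}\theta^{\eta_0}\qquad\text{if }\theta^{2(k-1)/\kappa}\ll\ell.
\end{equation}
Since $E_N\ll1$, the first claim is the case $\ell=1$.

Now let $r=1$. For $N^{1/2-k}\le|\alpha|\le N^{1-k}$, Lemma \ref{L5}(2) gives $E_N(\alpha)\ll(N^k|\alpha|)^{-\kappa}$, and this range contributes $O(N^{-\kappa/2})$. If $N^{1-k}\le\ell\le1$ and $\ell\le|\alpha|\le2\ell$, it gives $E_N(\alpha)\ll\ell^{\kappa/(k-1)}$. By \eqref{small}, this range contributes $O(N^{-k}\ell^\eta)$ with $\eta=\eta_0\kappa/(k-1)$. Sum over dyadic $\ell\le\varepsilon$.

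(3) Take $p=F$ and $\int g=1$, and let $N\to\infty$ in Lemma \ref{L5}(3). By Lemma \ref{L6}(1),
\[
|\Sg(a)\Sg(a')|\ll|a-a'|^{\kappa/(k-1)}\qquad(a\ne a'\text{ in }\Ra).
\]
A cube of side $\ell\gg\lambda^{2(k-1)/\kappa}$ therefore contains $O(\ell^r\lambda^{-2(k-1)r/\kappa})$ points with $|\Sg(a)|\ge\lambda$. Since $2(k-1)r<\kappa$, a dyadic summation proves the first claim. If $r=1$ and $\ell\le|a|\le2\ell\le2$, the choice $a'=0$ gives $\Sg(a)\ll\ell^{\kappa/(k-1)}$. The sum of $|\Sg(a)|/|a|$ over this range is then $O(\ell^{\kappa/(k-1)-2})$, which is summable over dyadic $\ell\le1$.

(4) By (1), (2) and (3) we may assume that $K$ has compact support. Fix $0<\theta<1$. By (3) the set
\[
\mathcal A=\{a\in\Ra\cap\operatorname{supp}K:|\Sg(a)|\,\|g\|_{L^1}\ge\theta\}
\]
is finite. We claim that there is $M$ such that, for large $N$, every $\alpha\in\operatorname{supp}K$ with $|E_N(\alpha)|\ge\theta$ lies within $MN^{-k}$ of $\mathcal A$. If not, there are $N_j\to\infty$ and $\alpha_j\in\operatorname{supp}K$ with $|E_{N_j}(\alpha_j)|\ge\theta$ and $N_j^k\operatorname{dist}(\alpha_j,\mathcal A)\to\infty$. We may assume that $\alpha_j\to a$. By Lemma \ref{L6}(2), $a\in\Ra$ and $N_j^k(\alpha_j-a)$ is bounded. By Lemma \ref{L6}(1), $a\in\mathcal A$, a contradiction.

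The claim remains true if we enlarge $M$ and add finitely many points of $\Ra$ to $\mathcal A$. For large $N$ the balls of radius $MN^{-k}$ around the points of $\mathcal A$ are disjoint. By \eqref{small}, their complement contributes $O(\theta^{\eta_0})$ to the left hand side of (4). By Lemma \ref{L6}(1), the ball around $a$ contributes
\[
\Sg(a)K(a)e(-a\cdot t)\int_{|\gamma|\le M}I(\gamma)e(-\gamma\cdot N^{-k}t)\,d\gamma+o(1),
\]
uniformly in $t$. By (1) and (3), if $\mathcal A$ and $M$ are large enough, the sum of these main terms is within $\theta$ of the main term in (4). Since $\theta$ is arbitrary, this proves the lemma, and with it both theorems.
\end{proof}

\section{Lattice points and Diophantine inequalities}

Taking $g=1$ on the domain, one obtains the optimal lattice point remainder, and the analogue of the Davenport-Lewis conjecture in every degree.

\begin{corollary}\label{C1}
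Let $F$ be a positive definite real form of degree $k$ with $m(F)>k(k-1)2^k$. Then
\[
\#\{n\in\Z^d:F(n)\le R^k\}=|\{F\le1\}|\,R^d+O(R^{d-k}).
\]
The remainder is $o(R^{d-k})$ if and only if $F$ is irrational. In this case the gaps between consecutive values of $F$ on $\Z^d$ tend to zero.
\end{corollary}

\begin{proof}
The upper bounds are parts (1) and (2) of Theorem \ref{T1}. If $F$ is proportional to an integer form, it takes $O(R^k)$ values on the $\asymp R^d$ integer points of $\{F\le R^k\}$. One of these values is taken $\gg R^{d-k}$ times, so the remainder is not $o(R^{d-k})$. If $F$ is irrational and $\varepsilon>0$ is fixed, the shell $R^k<F\le R^k+\varepsilon$ has volume $\asymp\varepsilon R^{d-k}$. Hence it contains integer points for all large $R$.
\end{proof}

The next corollary is the analogue of the Oppenheim conjecture, in quantitative form.

\begin{corollary}\label{C2}
Let $F$ be an irrational system satisfying \eqref{hyp}. For every box $\Pi\subset\R^r$ and every $g\in C_c^\infty(\R^d)$,
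\[
\sum_{F(n)\in\Pi}g(n/N)=\big(\rho(0)\,|\Pi|+o(1)\big)N^{d-kr}.
\]
If $F$ has a real zero at which its Jacobian has rank $r$, then $F(\Z^d)$ is dense in $\R^r$. In particular, every indefinite irrational form of degree $k$ with $m(F)>k(k-1)2^k$ has values dense in $\R$.
\end{corollary}

\begin{proof}
By linearity we may assume $g\ge0$. Apply Theorem \ref{T2} with $t=0$ to smooth majorants and minorants of the characteristic function of $\Pi$. If $g$ is supported near a nonsingular zero and is positive there, then $\rho(0)>0$ by the coarea formula. Finally, the real zeros of an indefinite form separate $\R^d$, so they form a set of dimension $d-1$. Since $m(F)\ge2$, they are not all singular.
\end{proof}

For systems of $r$ integer forms, Birch's theorem requires about $r(r+1)(k-1)2^{k-1}$ variables. Rydin Myerson \cite{RM1,RM2,RM3} reduced this to about $k2^kr$ when $k\le3$, and for generic systems when $k\ge4$. At the cost of a factor $k$, the genericity can be removed.

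\begin{corollary}\label{C3}
Let $F$ be a system of $r$ integer forms of degree $k$ in $d\ge k^22^kr$ variables, whose Jacobian has rank $r$ at every nonzero complex zero. Then
\[
\sum_{F(n)=0}g(n/N)=\Big(\rho(0)\sum_{a\in\Q^r\cap[0,1)^r}\Sg(a)+o(1)\Big)N^{d-kr},
\]
and the projective variety $F=0$ satisfies the Hasse principle.
\end{corollary}

\begin{proof}
Let $\beta\ne0$, say $\beta_1\ne0$, and let $Z$ be the zero set of $\nabla(\beta\cdot F)$. By Euler's identity, every point of $Z\cap\{F_2=\dots=F_r=0\}$ is a singular zero of the system, hence it is the origin. It follows that $\dim Z\le r-1$ and $m(F)\ge d-r+1$, which implies \eqref{hyp}. The forms are linearly independent, so $\Ra=\Q^r$.

Apply Theorem \ref{T2} with $t=0$ and $\Phi$ supported in $(-1,1)^r$, with $\Phi(0)=1$. The function $\Sg$ is $\Z^r$-periodic, and $\sum_{j\in\Z^r}\widehat\Phi(a+j)=1$ by the Poisson summation formula. This gives the asymptotic formula. The series converges absolutely, so as in \cite{B} it is the product of the local densities, and it is positive when there are nonsingular zeros in all $p$-adic fields. A nonsingular real zero gives $\rho(0)>0$ for a suitable $g$.
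\end{proof}

For cubic forms no hypothesis on the singular locus is needed. Pitman \cite{P} proved that a real cubic form in sufficiently many variables takes arbitrarily small values. Freeman \cite{F1} showed that $359\,551\,882$ variables suffice, and the best bound we know is Chow's $358\,823\,708$ \cite{C1}.

\begin{corollary}\label{C4}
If $F$ is any real cubic form in $d\ge145$ variables and $\varepsilon>0$, there is a nonzero $n\in\Z^d$ with $|F(n)|<\varepsilon$.
\end{corollary}

\begin{proof}
If $F$ is proportional to an integer form, it has a nontrivial integer zero by Davenport's theorem on cubic forms in at least $16$ variables \cite{D}. If $F$ is irrational and $m=m(F)\ge49$, apply Corollary \ref{C2}. It remains to consider $m\le48$.

Let $T$ be the symmetric trilinear form with $F(x)=T(x,x,x)$. Let $z$ be a smooth point of a component of codimension $m$ of the set $\{\nabla F=0\}$, and let $W\subset\C^d$ be the tangent space at $z$. For each $u\in W$ there is a curve $z+su+s^2v+\cdots$ along which $\nabla F$ vanishes. Comparing powers of $s$ gives
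\[
T(z,u,\cdot)=0,\qquad T(u,u,\cdot)+2T(z,v,\cdot)=0.
\]
Evaluating the second identity at $u$ and using the first, we get $F(u)=0$. Thus $F$ vanishes on $W$, and also on $\overline W$, since $F$ is real.

The spaces $W\cap\overline W$ and $W+\overline W$ are defined over $\R$. If the second has codimension $a$, the first has codimension $2m-a$. Decompose $x\in\R^d$ linearly as $x=u+v+y$, where $u$ ranges over the real points of $W\cap\overline W$, $u+v$ over those of $W+\overline W$, and $y$ over a complement. Then $v$ has $2(m-a)$ coordinates and $y$ has $a$.

Write $W+\overline W=(W\cap\overline W)\oplus W'\oplus\overline{W'}$ with $W'\subset W$. Every monomial of the restriction of $F$ to this space contains both a coordinate of $W'$ and a coordinate of $\overline{W'}$. Therefore
\[
|F(x)|\ll|v|^2|x|+|y|\,|x|^2.
\]
For $0<\tau<1$ and $P\ge1$, consider the symmetric convex body
\[
|u|\le P,\qquad|v|\le\tau P^{-1/2},\qquad|y|\le\tau P^{-2}.
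\]
On it $F\ll\tau$, and its volume is $\asymp\tau^{2m-a}P^{d-3m}$. Since $d>144\ge3m$, by Minkowski's theorem it contains a nonzero integer point when $P$ is large. Choose $\tau$ small.
\end{proof}

\section{Appendix: An example}

Let $d\ge193$ and $-1<\theta<1$, and consider the quartic form
\[
F(x)=\sum_{j=1}^dx_j^4+\theta\sum_{j=1}^dx_jx_{j+1}x_{j+2}x_{j+3},
\]
with indices modulo $d$. By the inequality of arithmetic and geometric means, $F(x)\ge(1-|\theta|)\sum x_j^4$ on $\R^d$. If $z\in\C^d$ and $z_j$ is a coordinate of largest modulus, then $|\partial_jF(z)|\ge4(1-|\theta|)|z_j|^3$. Hence $F$ is positive definite and $m(F)=d>192$.

By Corollary \ref{C1}, the number of integer points with $F(n)\le R^4$ differs from the volume by $O(R^{d-4})$. If $\theta$ is rational, this order is attained. If $\theta$ is irrational, however well it is approximated by rationals, the difference is $o(R^{d-4})$ and the gaps between the values of $F$ tend to zero.

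\end{document}
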